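\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title{An extreme value law and the sharp almost sure upper exponent
for the minimal gap of $n^2\alpha$ modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\delta_N(\alpha)$ be the smallest distance between the points $n^2\alpha \bmod 1$, $n\le N$.
For random $\alpha$ we prove that $W_N\delta_N$ converges to the exponential distribution. Here $W_N$ is an
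explicit arithmetic sum of order $N^2(\log N)^{-c}(\log\log N)^{-3/2}$, and $c=0.086\ldots$ is the
multiplication table constant. The smallest distances, counted up to rational ratio, converge to a Poisson
process. For almost every fixed $\alpha$ the exponential law holds in logarithmic density, and
$\delta_N(\alpha)\le(\log N)^{1+o(1)}N^{-2}$ for all large $N$, with the exponent $1$ best possible.
The proofs rest on a Chen--Stein identity for fractions whose denominators lie in an arbitrary set
of typical entries of the multiplication table.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and background}

\subsection{Extremes among the spacings of $n^2\alpha$}

Let $\TT=\mathbb{R}/\ZZ$, and let $\|x\|$ be the distance from $x$ to the nearest integer.
For $\alpha\in\TT$ we study the minimal gap
\begin{equation}\label{eq.gap}
\delta_N(\alpha)=\min_{1\le m<n\le N}\|n^2\alpha-m^2\alpha\|=\min_{q\in D_N}\|q\alpha\|,
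\end{equation}
where $D_N=\{n^2-m^2:1\le m<n\le N\}$. For $N$ independent uniform points of $\TT$, the minimal gap
multiplied by $N^2$ converges to the unit exponential law. We ask whether $\delta_N$ has a limit
law, and how large it can be along a typical sequence.

The sequence $n^2\alpha$ is a basic model for the spectrum of an integrable quantum system. Its pair
correlation is Poissonian for almost every $\alpha$ \cite{RS}, and the same is conjectured for its
correlations of all orders at the scale $1/N$ of the mean spacing \cite{RSZ}. See \cite{LRT} for
higher correlations of $n^d\alpha$ with $d$ large. The minimal gap lives on a much finer scale.
Following work on rectangular billiards \cite{BBRR}, Rudnick \cite{Rudnick} proved that
$\delta_N(\alpha)=N^{-2+o(1)}$ almost surely. At the level of logarithms the independent model fails,
because $D_N$ is essentially a multiplication table. By Ford's theorem \cite{Ford},
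\[
|D_N|\asymp\frac{N^2}{(\log N)^{c}(\log\log N)^{3/2}},\qquad
c=1-\frac{1+\log\log2}{\log 2}=0.086\ldots
\]

Aistleitner, El-Baz and Munsch \cite[Theorem 5]{AEM} determined how small $\delta_N$ can be; see
also \cite{Regavim}. In particular, for almost every $\alpha$,
\begin{equation}\label{eq.liminf}
\liminf_{N\to\infty}\frac{\log(N^2\delta_N(\alpha))}{\log\log N}=c-1 .
\end{equation}
They left the upper end of the range open, and conjectured a bound for general integer sequences
which for the squares reads
\begin{equation}\label{eq.conj}
\delta_N(\alpha)\le(\log N)^{\gamma}/|D_N|\quad\text{for every $\gamma>0$ and all large $N$.}
\end{equation}
The best upper bounds known to us come from the recent work of Hauke-Treuer and Munsch \cite{HM} on
uniform approximation with restricted denominators. For denominators of polynomial growth their general
estimate loses a factor $(\log N)^{1+o(1)}$ against the number of denominators. For the squares this
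corresponds to $\delta_N\le(\log N)^{1+c+o(1)}N^{-2}$. These results do not give the distribution of
$\delta_N$, and we know of no earlier limit law for it.

\subsection{Close returns and the multiplication table}

In this article we prove an extreme value law for $\delta_N$, and we show that the upper limit
corresponding to \eqref{eq.liminf} equals $1$.

A small gap is a close return of the rotation by $\alpha$ at a time in $D_N$. The close returns at
all times up to $N^2$ form a piece of a planar lattice, which is far from a Poisson process.
However, $D_N$ retains only a proportion $(\log N)^{-c+o(1)}$ of these times, and we show that
it acts as an independent thinning. This resembles Gallagher's derivation of the Poisson law for
primes from the Hardy--Littlewood conjectures \cite{Gallagher}. In contrast to that argument, we need no
asymptotic formula for the correlations of $D_N$, or even for its size.

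Instead we prove an approximate form of the identity $\EE\, Sf(S-1)=\EE S\,\EE f(S)$, which
characterizes the Poisson law and underlies the Chen--Stein method \cite{Chen}. We must show that a close
return at time $r$ has little influence on the other returns, for most $r$ in the multiplication
table. A variance estimate gives this for most \emph{integers} $r$. We then transfer the statement
to the table by means of a pseudorandom majorant. The variance estimate saves a power of $\log N$, so
a crude majorant suffices.

Several ingredients are borrowed. The majorant is based on Erd\H{o}s's observation that most entries
of the table have unusually many prime factors \cite{Erdos}. The use of majorants and Gowers norms
follows Green and Tao \cite{GT}, and testing the majorant against the square of a dual function is the
densification idea of Conlon, Fox and Zhao \cite{CFZ}. The variance estimate is an overlap computation
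in the tradition of Duffin and Schaeffer \cite{DS}. Weighting a reduced fraction by its least admissible
multiple is the device in Catlin's conjecture, and is used for minimal gaps in \cite[Theorem 3]{AEM}.

The paper is arranged as follows. Section \ref{sec.results} states the main results.
Section \ref{sec.general} gives three key propositions and deduces the theorems from them.
Section \ref{sec.remarks} discusses clustering and the normalizing sequence, and
Section \ref{sec.proofs} proves the propositions.

\section{Statement of the main results}\label{sec.results}

We write $\PP$, $\EE$ and $\|\cdot\|_k$ for Lebesgue measure, integral and $L^k$ norm on $\TT$.
The notation $f\ll g$ means $f=O(g)$, and $f\asymp g$ means $f\ll g\ll f$. The letter $p$ denotes a
prime, $\varphi$ is Euler's function, $\omega(n)$ is the number of primes dividing $n$, and
$\omega_X(n)$ counts those which are at most $X$. We put $(x)_k=x(x-1)\cdots(x-k+1)$.
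A \emph{fraction} $a/r$ is always in lowest terms, with $a\in\ZZ$ and $r\ge1$.

\subsection{Convergence to an extreme value distribution}

For $r\geq 1$ let $m_N(r)$ be the least $m\ge1$ with $mr\in D_N$, with $m_N(r)=\infty$ if there is none.
Define
\begin{equation}\label{eq.WN}
W_N=2\sum_{r\ge1}\frac{\varphi(r)}{r\,m_N(r)} .
\end{equation}
This is a finite sum.

\begin{thm}\label{thm.evl}
We have $W_N\asymp N^2(\log N)^{-c}(\log\log N)^{-3/2}$. For every absolutely continuous probability
measure $\mu$ on $\TT$ and every $t\ge0$,
\[
\lim_{N\to\infty}\mu\{\alpha:W_N\delta_N(\alpha)>t\}=e^{-t}.
\]
\end{thm}

Thus the limit law is the same as for independent points, although the scale is different.
To describe the next smallest distances, let $\xi_N=\xi_N(\alpha)$ be the point process on
$[0,\infty)$ with one point
\[
W_N\,m_N(r)\,|r\alpha-a|
\]
for each fraction $a/r$ with $m_N(r)<\infty$. By \eqref{eq.gap}, its first point is $W_N\delta_N(\alpha)$.

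\begin{thm}\label{thm.poisson}
Under every absolutely continuous probability measure on $\TT$, the process $\xi_N$ converges in
distribution to the Poisson process of unit intensity on $[0,\infty)$.
\end{thm}

\begin{rmk}
Let $\alpha$ be irrational, and group the distances $\|q\alpha\|$, $q\in D_N$, into classes under
rational ratio. Each class consists of multiples of a single number $|r\alpha-a|$. The points of
$\xi_N$ below $W_N/2$ are exactly the least elements of these classes, multiplied by $W_N$.
\end{rmk}

\subsection{Almost sure behaviour of the minimal gap}

The exponential law can be observed along a single typical sequence.

\begin{thm}\label{thm.as}
For almost every $\alpha$ and all $t\ge0$,
\[
\lim_{X\to\infty}\frac1{\log X}\sum_{2\le N\le X}\frac1N\,1_{\{W_N\delta_N(\alpha)>t\}}=e^{-t}.
\]
\end{thm}

Our last result concerns the exceptional $N$ at which the minimal gap is largest.

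\begin{thm}\label{thm.upper}
For almost every $\alpha$ and every $\gamma>0$,
\begin{equation}\label{eq.upper}
\delta_N(\alpha)\le\frac{(\log N)^{1+\gamma}}{N^2}\quad\text{for all large }N,
\end{equation}
while
\begin{equation}\label{eq.lower}
\limsup_{N\to\infty}\frac{N^2\delta_N(\alpha)}{\log N\log\log N}=\infty .
\end{equation}
In particular $\limsup_{N}\log(N^2\delta_N(\alpha))/\log\log N=1$.
\end{thm}

Together with \eqref{eq.liminf}, these results show that the exponent of $\log N$ in $N^2\delta_N$ has
lower limit $c-1$, typical value $c$ and upper limit $1$. The bound \eqref{eq.conj} fails
for the squares, and the correct factor in place of $(\log N)^{\gamma}$ is $(\log N)^{1-c+o(1)}$.
The lower bound \eqref{eq.lower} is the easier half of the theorem. The upper bound requires a fourth
moment, since the diagonal term in a second moment leads only to the exponent $1+c$.

\section{General estimates for counting fractions and proof of main theorems}\label{sec.general}

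\subsection{The majorant and the key estimates}

Let $N$ be large, and put
\[
Q=4N^2,\qquad L=\log Q,\qquad \ell=\log L,\qquad \rho=L^{-c}\ell^{-3/2}.
\]
The table $\MM=\{uv:1\le u,v\le 2N\}\subset[1,Q]$ contains $D_N$ and is closed under taking
divisors. Hence $m_N(r)=m<\infty$ implies that $r\in\MM$ and $r\le Q/m$. We write $O(L^{-\infty})$
for a quantity that is $O(L^{-C})$ for every $C$. Set
\[
\beta=\frac1{\log2},\quad \kappa=\beta-1\in(0,1),\quad
w=e^{\ell^2},\quad z=Q^{1/\ell^3},\quad R=Q^{1/\ell},
\]
and note that $c=\beta\log\beta-\kappa$. For $X\in\{w,z\}$ let $\Pi_X=\prod_{p\le X}p$, and define
\begin{equation}\label{eq.nu}
\nu_X(n)=\prod_{p\le X}\Big(1+\frac\kappa p\Big)^{-1}
\sum_{d\mid(n,\Pi_X),\ d\le R}\kappa^{\omega(d)},\qquad n\in\ZZ .
\end{equation}
Exchanging the order of summation gives $\sum_{1\le n\le Q}\nu_X(n)\le Q$. Fix $\eps\in(0,1/100)$ and let
\[
\II=(QL^{-\eps},Q]\cap\ZZ,\qquad \GG=\{r\in\II:\rho L^{\eps}\nu_z(r)\ge1\},
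\]
so that
\begin{equation}\label{eq.major}
1_{\GG}\le\rho L^\eps\nu_z .
\end{equation}
The first proposition contains all that we need about the multiplication table.

\begin{prop}\label{prop.table}
The following hold.
\begin{enumerate}
\item[(i)] $\#\{r\in\MM:r\le X\}\ll\rho X\log(2Q/X)+Q^{3/4}$ for $1\le X\le Q$.
\item[(ii)] $W_N\asymp|D_N|\asymp\sum_{r\in D_N}\varphi(r)/r\asymp\rho Q$.
\item[(iii)] $|\MM\setminus\GG|\ll\rho QL^{-\eps/4}$.
\end{enumerate}
\end{prop}

Next choose a parameter $H$ with $1/\rho\le H\le L^2$, and put $\eta=H/Q$ and $\Lambda=\rho H\ge1$.

\begin{defn}
A \emph{window} is a triple $\WW=(A,J,\tau)$, where $A$ is any subset of $\GG$,
$J\subset[-\eta,\eta]$ is an interval and $|\tau|\le\eta/Q$. We put
\[
\WW(\alpha)=\{a/r:\ r\in A,\ r(\alpha+\tau)-a\in J\},
\]
and call $S(\alpha)=\#\WW(\alpha)$ the \emph{count} of the window.
\end{defn}

The count is $1$-periodic and $\EE S=|J|\sum_{r\in A}\varphi(r)/r$. The fractions in $\WW(\alpha)$
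are $Q^{-2}$-separated and lie within $\eta L^\eps/Q$ of $\alpha+\tau$, so $S\le L^3$ everywhere.
The next two estimates are uniform in $H$ and in the windows.

\begin{prop}\label{prop.moment}
For each fixed integer $k\geq1$, the count of a window satisfies $\|S\|_k\ll\Lambda L^{3\eps}$.
\end{prop}

\begin{prop}\label{prop.stein}
Fix $k$. Let $\WW_0,\dots,\WW_n$, with $n\le L$, be windows, not necessarily distinct, with counts
$S_0,\dots,S_n$. Let $P$ be a real polynomial of degree at most $k$ whose coefficients are
$O(L^k)$. Put $F=P(S_1,\dots,S_n)$, and for a fraction $v$ put
\[
F_v(\alpha)=P\big(\#(\WW_1(\alpha)\setminus\{v\}),\dots,\#(\WW_n(\alpha)\setminus\{v\})\big).
\]
Let $\Gamma=\sum_v(F-F_v)^2$. Then
\[
\Big|\,\EE\sum_{v\in\WW_0(\alpha)}F_v(\alpha)-\EE S_0\,\EE F\,\Big|
\ll\frac{\Lambda L^{2\eps}}{\sqrt H}\,\big(\EE(F^2+\Gamma)\big)^{1/2}+L^{-\infty}.
\]
\end{prop}

\subsection{Factorial moments and local averages}

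Let $B\subset[0,\infty)$ be a finite union of bounded intervals, of total length $|B|$. Fix an integer
$K\ge1$ and take $\eps=c/(100K)$. Let $\xi'_N(B)$ count those points of $\xi_N$ in $B$ for which
$r\in\GG$ and $m_N(r)\le L^\eps$. For $1\le k\le K$ put
\[
G_N=(\xi'_N(B))_k-|B|^k .
\]
Let $\overline G_N(\alpha)$ be the average of $G_N(\alpha+\tau_j)$ over the shifts
\[
\tau_j=\frac{jL^{2\eps}}{\rho Q^2},\qquad j\in\ZZ,\quad 0\le j<L^\eps .
\]

\begin{lemma}\label{lem.local}
We have
\[
\EE\big(\xi_N(B)-\xi'_N(B)\big)\ll L^{-\eps/4},\qquad
\|G_N\|_2\ll1,\qquad \|\overline G_N\|_2\ll L^{-\eps/8}.
\]
\end{lemma}

\begin{proof}
The denominator $r$ contributes $2|B|\varphi(r)/(W_Nr\,m_N(r))$ to $\EE\xi_N(B)$. Hence
$\EE\xi_N(B)=|B|$. By Proposition \ref{prop.table}, the discarded denominators contribute
\[
\ll\frac1{\rho Q}\bigg(|\MM\setminus\GG|+
\sum_{L^\eps<m\le Q}\Big(\frac{\rho Q\log 2m}{m^2}+\frac{Q^{3/4}}{m}\Big)\bigg)\ll L^{-\eps/4}.
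\]
This is the first assertion.

Take $H=L^{4\eps}/\rho$, so that $\Lambda=L^{4\eps}$. For $i\ne j$, let $U$ and $V$ be the values of
$\xi'_N(B)$ at $\alpha+\tau_i$ and $\alpha+\tau_j$. Recall that $W_N\asymp\rho Q$. Sorting the fractions by the value
of $m_N(r)$ and by the component of $B\cup(-B)$, we write each of $U,V$ as a sum of the counts of
$O(L^\eps)$ disjoint windows. No fraction is counted by both $U$ and $V$. Indeed, that would force
$r|\tau_i-\tau_j|\ll1/(\rho Q)$, whereas $r|\tau_i-\tau_j|\ge L^\eps/(\rho Q)$ for $r\in\II$.
Also $U$ is at most the count of $(\GG,[-\eta,\eta],\tau_i)$, and similarly for $V$. So
$\|U+V\|_{4K}\ll L^{7\eps}$ by Proposition \ref{prop.moment}.

Let $l\ge1$, $l'\ge0$, $l+l'\le2K$, and put $F=(U)_{l-1}(V)_{l'}$. The sum of $F_v$ over the fractions counted by $U$
is $(U)_l(V)_{l'}$, and $F^2+\Gamma\ll(1+U+V)^{4K}$. We apply Proposition \ref{prop.stein} with each
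window of $U$ as $\WW_0$ and add the results. Since $H\ge L^c$, we obtain
\[
\EE (U)_l(V)_{l'}=\EE U\cdot\EE (U)_{l-1}(V)_{l'}+O(L^{-c/2+21K\eps}).
\]
The error is $O(L^{-\eps})$, and $\EE U=|B|+O(L^{-\eps/4})$. The same holds with $U$ and $V$ exchanged. By induction,
\[
\EE (U)_l(V)_{l'}=|B|^{l+l'}+O(L^{-\eps/4}),\qquad l,l'\ge0,\quad l+l'\le2K .
\]
The case $l'=0$ gives $\|G_N\|_2\ll1$. The cases $l,l'\in\{0,k\}$ give
$\EE\,G_N(\cdot+\tau_i)G_N(\cdot+\tau_j)\ll L^{-\eps/4}$. Averaging over $i$ and $j$, we find
$\|\overline G_N\|_2^2\ll L^{-\eps}+L^{-\eps/4}$.
\end{proof}

We shall combine this lemma with the Bonferroni inequalities. For an integer $S\ge0$, they say that
$\sum_{k=0}^{K}(-1)^k(S)_k/k!$ is at least $1_{\{S=0\}}$ when $K$ is even, and at most $1_{\{S=0\}}$ when $K$ is odd.

\subsection{Proof of main theorems}

\paragraph{Proof of Theorems \ref{thm.evl} and \ref{thm.poisson}.}
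The order of $W_N$ is given by Proposition \ref{prop.table}. By approximation in total variation we may
assume that $\mu$ has a continuous density $f$. The shifts $\tau_j$ tend to zero uniformly in $j$, so
Lemma \ref{lem.local} gives
\[
\EE fG_N=\EE f\overline G_N+o(1)=o(1).
\]
Thus under $\mu$ the $k$th factorial moment of $\xi'_N(B)$ tends to $|B|^k$ for $k\le K$, and the mean of
$\xi_N(B)-\xi_N'(B)$ tends to zero. Applying the Bonferroni inequalities and then letting $K\to\infty$, we obtain
\[
\int\xi_N(B)\,d\mu\to|B|,\qquad \mu\{\xi_N(B)=0\}\to e^{-|B|}.
\]
The case $B=[0,t]$ is Theorem \ref{thm.evl}. By Kallenberg's criterion \cite[Theorem A.1]{LLR},
these two limits for all finite unions of bounded intervals imply Theorem \ref{thm.poisson}.
\hfill$\square$

\paragraph{Proof of Theorem \ref{thm.as}.}
We use the standard covariance argument for almost sure limit theorems, as in \cite{LP}.
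By monotonicity it suffices to treat each rational $t$. Apply Lemma \ref{lem.local} with $B=[0,t]$.
The step function $G_N$ has $O(Q^2)$ jumps on $\TT$ and is $O(L^{3K})$. Therefore
\[
\|G_N(\cdot+\tau)-G_N\|_2^2\ll|\tau|Q^2L^{6K}.
\]
Suppose that $\log(N'/N)\ge\sqrt{\log N'}$. The shifts associated with $N'$ are $O(N'^{-4}\log N')$, so
they change $G_N$ by $O(1/\log N')$ in $L^2$. By translation invariance,
\[
\EE\,G_NG_{N'}=\EE\,G_N\overline G_{N'}+O(1/\log N')\ll(\log N')^{-\eps/8}.
\]
For the other pairs $N\le N'$ we use $\EE\,G_NG_{N'}\ll1$. Write
$\mathcal A_X(a_N)=(\log X)^{-1}\sum_{N_0\le N\le X}a_N/N$, with $N_0$ fixed and large. It follows that
\[
\EE\,\mathcal A_X(G_N)^2\ll(\log X)^{-\eps/8},\qquad
\EE\,\mathcal A_X\big(\xi_N(B)-\xi'_N(B)\big)\ll(\log X)^{-\eps/4}.
\]
Both bounds are summable along $X_i=\exp(i^{16/\eps})$. Hence, almost surely along this sequence,
\[
\mathcal A_X\big((\xi'_N(B))_k\big)\to t^k\quad(k\le K),\qquad
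\mathcal A_X\big(\xi_N(B)-\xi'_N(B)\big)\to0 .
\]
The summands are non-negative and $\log X_{i+1}/\log X_i\to1$, so these limits hold as $X\to\infty$.
The Bonferroni inequalities, with $K\to\infty$, now give
$\mathcal A_X(1_{\{\xi_N(B)=0\}})\to e^{-t}$ almost surely.
\hfill$\square$

\paragraph{Proof of Theorem \ref{thm.upper}.}
Let $0<\gamma<1$, $\eps=\gamma/100$ and $H=L^{1+\gamma}$. Let $S$ be the count of the window
$(D_N\cap\GG,[-\eta,\eta],0)$. If $S\geq1$ then $\delta_N\le\eta$. By Proposition \ref{prop.table}
we have $\lambda:=\EE S\asymp\Lambda$. Put $Z=S-\lambda$ and $M_4=1+\EE Z^4$.

We apply Proposition \ref{prop.stein} to $F=(Z+1)^3$, with $k=7$. Here $F_v=Z^3$ for each fraction $v$ in the window, and
$\Gamma=S(3Z^2+3Z+1)^2$. By Proposition \ref{prop.moment} and Markov's inequality, the set
$\{S>\lambda L^{4\eps}\}$ has measure $O(L^{-\infty})$. On this set $F^2+\Gamma\le L^{O(1)}$, and off it
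$F^2+\Gamma\ll\lambda^2L^{8\eps}(1+Z^4)$. Hence
\[
\EE\,SZ^3=\lambda\,\EE(Z+1)^3+O\big(\lambda^2L^{6\eps}H^{-1/2}M_4^{1/2}\big).
\]
Since $SZ^3=Z^4+\lambda Z^3$, $\EE Z=0$ and $\EE Z^2\le M_4^{1/2}$, this gives
\[
M_4\ll\big(\lambda+\lambda^2L^{6\eps}H^{-1/2}\big)M_4^{1/2}.
\]
As $\lambda=L^{1+\gamma-c+o(1)}$ and $c<1/2$, we conclude that
\[
\PP\{\delta_N>L^{1+\gamma}/Q\}\le\PP\{S=0\}\le\frac{M_4}{\lambda^4}
\ll\frac1{\lambda^2}+\frac{L^{12\eps}}H\ll L^{-1-\gamma/2}.
\]
This is summable along $N=2^i$. Since $\delta_N$ is non-increasing and $\gamma$ is arbitrary,
the Borel--Cantelli lemma proves \eqref{eq.upper}.

For \eqref{eq.lower}, fix $C\ge1$. For large $r$ put $h(r)=C\log r\log\log r$ and
$N(r)=\lfloor\sqrt{rh(r)/2}\rfloor$. Let $\mathcal B$ be the set of large $r$ that divide no element of
$D_{N(r)}$. A large $r\le X$ outside $\mathcal B$ belongs to the table $\MM$ associated with $N(X)$.
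By Proposition \ref{prop.table}(i) there are $o(X)$ such $r$. Thus $\mathcal B$ has density one.
Since $\varphi(r)/r$ has positive mean, partial summation shows that $\psi(r)=1_{\mathcal B}(r)/(rh(r))$ satisfies
$\sum_r\psi(r)\varphi(r)/r=\infty$.

For any $\psi\geq0$ with this property, almost every $\alpha$ admits
infinitely many fractions with $|r\alpha-a|\le\psi(r)$ \cite{KM}; the present case is already covered by \cite{DS}.
For irrational $\alpha$, each such $r$ lies in $\mathcal B$. With $N=N(r)$, every $q\in D_N$ then satisfies
\[
\|q\alpha\|\ge\frac1r-\frac{N^2}{r^2h(r)}\ge\frac1{2r}.
\]
Hence $N^2\delta_N(\alpha)\ge(C/2+o(1))\log N\log\log N$ for infinitely many $N$. Now let $C\to\infty$
through the integers.
\hfill$\square$

\section{Further remarks on clustering and the normalizing sequence}\label{sec.remarks}

Small distances cluster in two ways. First, many pairs $(m,n)$ can have the same difference
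$n^2-m^2$. The expected number of pairs at distance at most $t/W_N$ is $N(N-1)t/W_N$, which tends
to infinity. So the moments of the number of close pairs cannot identify the law in Theorem \ref{thm.evl}.

Second, distinct elements of $D_N$ can come from the same fraction. If the events
$\{\|q\alpha\|\le x\}$, $q\in D_N$, were independent, the normalization would be $2|D_N|$.
The ratio $\theta_N=W_N/(2|D_N|)$ therefore plays the role of the extremal index \cite{LLR}.

\begin{prop}
The sequence $\theta_N$ is eventually contained in a compact subinterval of $(0,1)$, and
$\PP\{2|D_N|\delta_N>t\}-e^{-\theta_Nt}\to0$ uniformly in $t\geq0$.
\end{prop}

\begin{proof}
The convergence in Theorem \ref{thm.evl} is uniform in $t$, since the limit is continuous.
Proposition \ref{prop.table}(ii) gives $\theta_N\gg1$. From $\sum_{r\mid q}\varphi(r)=q$ we have
\begin{equation}\label{eq.DN}
|D_N|=\sum_{r\ge1}\frac{\varphi(r)}r\sum_{m:\,mr\in D_N}\frac1m .
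\end{equation}
The sum $W_N/2$ keeps only the least $m$ for each $r$. If $r\in D_{\lfloor N/2\rfloor}$, both $r$ and
$4r$ lie in $D_N$. Hence
$|D_N|-W_N/2\ge\frac14\sum_{r\in D_{\lfloor N/2\rfloor}}\varphi(r)/r\gg|D_N|$.
\end{proof}

We do not decide whether $\theta_N$ or $W_N/(\rho Q)$ converges. These are questions about the multiplication
table alone, and in its permutation analogue the asymptotic formula involves a periodic factor \cite{GS}.
Our argument also leaves open the conjecture of \cite{RSZ} at the mean spacing.

\section{Proofs of the key estimates}\label{sec.proofs}

We first record two facts about the majorant. Let $\nu_X^*$ be defined by \eqref{eq.nu} without the condition
$d\le R$. Then
\[
\nu_X^*=\prod_{p\le X}u_p,\qquad u_p(n)=\frac{1+\kappa1_{p\mid n}}{1+\kappa/p}.
\]
Put $\sigma=1/\log z$, so that $R^\sigma=w$ and $p^\sigma\le e$ for $p\le z$. Inserting the factor
$(d/R)^\sigma$ into the omitted terms and using $1+\kappa e<3$, we get
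\begin{equation}\label{eq.rankin}
0\le\nu_X^*(n)-\nu_X(n)\le w^{-1}3^{\omega_z(n)}.
\end{equation}
Next let $n_1,\dots,n_k$ be random residues modulo $p$, each uniformly distributed. Expanding the product shows that
the mean of $u_p(n_1)\cdots u_p(n_k)$ is
\begin{equation}\label{eq.local}
\begin{cases}
1+O_k(p^{-2})&\text{if the $n_i$ are pairwise independent},\\
1+O_k(p^{-1})&\text{in all cases}.
\end{cases}
\end{equation}

\subsection{Proof of Proposition \ref{prop.table}}

We use two results of Ford \cite{Ford}. For large $y\le\sqrt x$, the number of integers up to $x$ with a
divisor in $(y,2y]$ is $\asymp x(\log y)^{-c}(\log\log y)^{-3/2}$. The number of distinct products $uv$ with
$1\le u,v\le y$ is $\asymp y^2(\log y)^{-c}(\log\log y)^{-3/2}$.

\paragraph{Part (i).}
Let $Q^{3/4}\le x\le Q$. An element of $\MM\cap(x/2,x]$ has a divisor in $(x/(2\sqrt Q),\sqrt x\,]$.
This range is covered by $O(\log(2Q/x))$ intervals $(y,2y]$ with $Q^{1/4}/4\le y\le\sqrt x$. So there
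are $O(\rho x\log(2Q/x))$ such elements. Sum over $x=2^{-i}X\ge Q^{3/4}$, and count the remaining elements trivially.

\paragraph{Part (ii).}
The set $D_N$ lies in $\MM$ and contains $4uv=(v+u)^2-(v-u)^2$ whenever $1\le u<v\le N/2$. Hence
$|D_N|\asymp\rho Q$. If $p\mid r\in\MM$ then $r/p\in\MM$, so part (i) gives
\[
\sum_{r\in D_N}\sum_{p\mid r}\frac1p\ll
\sum_{p\le Q}\Big(\frac{\rho Q\log2p}{p^2}+\frac{Q^{3/4}}p\Big)\ll|D_N| .
\]
Since $\varphi(r)/r\ge\exp(-2\sum_{p\mid r}1/p)$, Jensen's inequality gives
$\sum_{r\in D_N}\varphi(r)/r\gg|D_N|$. Finally
$\sum_{r\in D_N}\varphi(r)/r\le W_N/2\le|D_N|$, by \eqref{eq.WN} and the identity \eqref{eq.DN}.

\paragraph{Part (iii).}
Suppose that $r\in\II$, $(r,\Pi_z)\le R$ and $\omega_z(r)\ge(\beta-\eps)\ell$. Then Mertens' theorem gives
\[
\nu_z(r)=\nu_z^*(r)\ge L^{(\beta-\eps)\log\beta-\kappa+o(1)}=L^{c-\eps\log\beta+o(1)}.
\]
As $\log\beta<1$, it follows that $r\in\GG$. We count the $r\in\MM$ that violate each of the three conditions.

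By part (i), there are $O(\rho QL^{-\eps}\ell)$ elements outside $\II$. The number of $r\le Q$ with
$(r,\Pi_z)>R$ is at most
\[
\frac1w\sum_{r\le Q}(r,\Pi_z)^\sigma\le\frac Qw\prod_{p\le z}\Big(1+\frac{p^\sigma-1}p\Big)\ll\frac Qw .
\]
For the third condition, write $r=uv$ with $u,v\le2N$. There are $O(Q/L)$ pairs with $(u,v)>L$.
For the other pairs $\omega((u,v))=o(\ell)$, so $\omega_z(uv)\ge\omega_z(u)+\omega_z(v)-o(\ell)$.
Put $\vartheta=\beta/2<1$. The number of these pairs with $\omega_z(uv)<(\beta-\eps)\ell$ is at most
\[
\vartheta^{-(\beta-\eps+o(1))\ell}\Big(\sum_{u\le2N}\vartheta^{\omega_z(u)}\Big)^2
\le QL^{-(\beta-\eps)\log\vartheta+2(\vartheta-1)+o(1)}=QL^{-c+\eps\log\vartheta+o(1)}.
\]
Here we used the bound $\sum_{n\le x}f(n)\ll x\exp(\sum_{p\le x}(f(p)-1)/p)$ for multiplicative
$f$ with $0\le f\le1$; see \cite[Chapter 0]{HT}. Since $\log\vartheta=-0.326\ldots<-1/4$, the proof is complete.
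\hfill$\square$

\subsection{Proof of Proposition \ref{prop.moment}}\label{sec.moment}

We begin by describing the fractions near a given one. Let $a/r$ be a fraction with $r\in\II$, and
let $\alpha=(a+y)/r$ with $|y|\le\eta$. Let $x\in[1,r]$ be the inverse of $a$ modulo $r$, say $ax-b_0r=1$.
Every $(b,s)\in\ZZ^2$ is uniquely of the form $h(b_0,x)+j(a,r)$, and then $h=as-br$ and
\begin{equation}\label{eq.coord}
s=hx+jr,\qquad s\alpha-b=\frac{h+sy}r .
\end{equation}
The fractions $b/s\ne a/r$ correspond to the coprime pairs $(h,j)$ with $h\ne0$ and $s\ge1$.
If also $s\le Q$ and $|s\alpha-b|\le3\eta$, then $(h,j)$ belongs to
\[
\mathcal H=\{(h,j)\in\ZZ^2:\ \gcd(h,j)=1,\ 0<|h|\le4H,\ |j|\le5L^2\}.
\]

To prove the proposition we may assume that the window is $(\GG,[-\eta,\eta],0)$. Use these coordinates around the first
of $k$ distinct fractions. By \eqref{eq.major},
\begin{equation}\label{eq.fact}
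\EE(S)_k\le\frac{2\eta L^\eps}Q(\rho L^\eps)^k
\sum_{r\in\II}\sum_{x=1}^{Q}\ \sum_{(h_i,j_i)}\nu_z(r)\prod_{i=2}^k\nu_z(h_ix+j_ir).
\end{equation}
The inner sum is over pairwise non-proportional $(h_2,j_2),\dots,(h_k,j_k)\in\mathcal H$ such that
$1\le h_ix+j_ir\le Q$ for all $i$.

Cover the range of $(r,x)$ by $O(Q)$ lattice squares of side $\sqrt Q=2N$, each with a corner $(r_0,x_0)$
in that range. If $1\le hx+jr\le Q$ somewhere in a square, then $|hx_0+jr_0|\le2Q$. So only
$O(HL^\eps)$ pairs $(h,j)$ are relevant to each square.

Fix a square and a tuple of pairs, and expand the product in \eqref{eq.fact} by \eqref{eq.nu}. There are at most $R^k$ terms, each bounded by $1$
and periodic with period at most $R^k$. Thus the mean of the product over the square differs from its
mean over $(\ZZ/\Pi_z\ZZ)^2$ by $O(R^{2k}/\sqrt Q)=o(1)$. In the latter mean we bound $\nu_z$ by $\nu_z^*$
and factorize over the primes. The forms $r$ and $h_ix+j_ir$ are primitive, so each is uniform modulo
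every $p$. They are pairwise independent unless $p$ divides the product $D$ of their pairwise
determinants, and $0<|D|\le L^{O(1)}$. By \eqref{eq.local} the mean is
$\ll\prod_{p\mid D}(1+O(1/p))\le L^{o(1)}$. Therefore
\[
\EE(S)_k\le\frac{\eta L^\eps}Q(\rho L^\eps)^k\,Q^2(HL^\eps)^{k-1}L^{o(1)}=\Lambda^kL^{2k\eps+o(1)} .
\]
Since $\Lambda\ge1$, the bound for the ordinary moments follows.
\hfill$\square$

\subsection{Removing the large primes from the majorant}

The next lemma allows us to replace $\nu_z$ by $\nu_w$. The gain is that $\nu_w$ is at most $L^{o(1)}$
outside a negligible set. Put $\Delta=\nu_z-\nu_w$.

\begin{lemma}\label{lem.uniform}
Fix $m$. For $1\le i\le m$ let $\psi_i=j_ir+h_ix+h_i'x'$ be linear forms with integer coefficients of modulus
at most $5L^2$ and with $(h_i,h_i')\ne(0,0)$. Let $f_i:\ZZ\to[-1,1]$ be arbitrary, and let
$\mathcal P\subset[1,Q]$ be an arithmetic progression of integers. Then
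\[
\Big|\sum_{r\in\mathcal P}\ \sum_{1\le x,x'\le Q}\Delta(r)\prod_{i=1}^mf_i(\psi_i(r,x,x'))\Big|
\le Q^3L^{O(1)}w^{-2^{-m-2}} .
\]
\end{lemma}

\begin{proof}
Put $n=m+2$. For a real function $f$ on a finite abelian group, $\|f\|_{U^n}^{2^n}$ is the mean of
$\prod_{I\subset\{1,\dots,n\}}f(t_0+\sum_{i\in I}t_i)$ over $t_0,\dots,t_n$. We use the standard facts
that this extends to a norm on complex functions, that it is invariant under multiplication by characters,
and that it is at most the normalized $L^{2^n}$ norm; see \cite[Chapter 11]{TV}.

We first work on $\ZZ/\Pi_z\ZZ$. Write $\nu_z^*-\nu_w^*=\nu_w^*(f-1)$, where $f=\prod_{w<p\le z}u_p$.
The norm of this product is the product of the norms, by the Chinese remainder theorem. The $2^n$ forms
$t_0+\sum_{i\in I}t_i$ are pairwise independent modulo every prime. By \eqref{eq.local}, we have
$\|\nu_w^*\|_{U^n}\ll1$, and the product of $f$ over any subset of these forms has mean $1+O(1/w)$.
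Expanding gives $\|f-1\|_{U^n}^{2^n}\ll1/w$. The right side of \eqref{eq.rankin} has $L^{2^n}$ norm at most
$L^{O(1)}/w$. Hence
\begin{equation}\label{eq.gowers}
\|\Delta\|_{U^n(\ZZ/\Pi_z\ZZ)}\ll w^{-2^{-n}} .
\end{equation}

Now choose a prime $M\in[100L^2Q,200L^2Q]$, and identify $\ZZ/M\ZZ$ with the integers in $(-M/2,M/2)$.
As $M>2Q$, a cube modulo $M$ with all vertices in $[1,Q]$ is a cube in $\ZZ$. So
$M^{n+1}\|\Delta1_{[1,Q]}\|_{U^n}^{2^n}$ is the sum of $\prod_I\Delta(t_0+\sum_{i\in I}t_i)$ over the
integer points of a convex body in $[-Q,Q]^{n+1}$. Expanding by \eqref{eq.nu} produces $R^{O(1)}$ bounded terms, each
periodic with period $R^{O(1)}$. The sum therefore equals the volume of the body times the mean modulo
$\Pi_z$, up to $O(Q^nR^{O(1)})$. Since $R=Q^{o(1)}$, \eqref{eq.gowers} gives
$\|\Delta1_{[1,Q]}\|_{U^n}\ll w^{-2^{-n}}$. The Fourier coefficients of $1_{\mathcal P}$ on $\ZZ/M\ZZ$
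have absolute sum $O(\log M)$. Hence $f_0=\Delta1_{\mathcal P}$ satisfies
$\|f_0\|_{U^n}\ll Lw^{-2^{-n}}$.

It remains to apply the generalized von Neumann argument. Add the forms $x,x'$ and the functions $1_{[1,Q]}$ to our list.
The sum in the lemma is then $M^3$ times the mean of $f_0(r)\prod_{i\le n}f_i(\psi_i)$ over $(\ZZ/M\ZZ)^3$.
Since $(h_i,h_i')\not\equiv(0,0)$, there is a vector $e_i\in(\ZZ/M\ZZ)^3$ with $r$-coordinate $1$ and $\psi_i(e_i)=0$.
Translate $(r,x,x')$ by $\sum t_ie_i$ and average over $t_1,\dots,t_n$. The factor $f_i$ does not depend on
$t_i$, while $f_0$ is evaluated at $r+\sum t_i$. Applying the Cauchy--Schwarz inequality $n$ times removes
$f_1,\dots,f_n$ in turn and bounds the mean by $\|f_0\|_{U^n}$.
\end{proof}

\subsection{A variance estimate for arbitrary weights}

Call $r\in[1,Q]$ \emph{regular} if $\omega_w(r)\le\ell/\sqrt{\log\ell}$. With
$m=\lceil\ell/\sqrt{\log\ell}\,\rceil$, the number of irregular $r$ is at most
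\begin{equation}\label{eq.irregular}
\frac Q{m!}\Big(\sum_{p\le w}\frac1p\Big)^m=Q\exp\big(-(1+o(1))\ell\sqrt{\log\ell}\,\big)\ll QL^{-\infty}.
\end{equation}
For regular $r$ we have $\nu_w(r)\le2^{\omega_w(r)}\le L^{o(1)}$. Moreover, for fixed $\theta\in(0,1)$,
\begin{equation}\label{eq.divisor}
\sum_{d\mid r}d^{-\theta}\le(1-2^{-\theta})^{-\omega_w(r)}(1-w^{-\theta})^{-2L}\le L^{o(1)} .
\end{equation}

\begin{lemma}\label{lem.variance}
Let $g$ be a real function supported on the regular integers, and let $J\subset[-\eta,\eta]$ be an interval.
Put $T(\alpha)=\sum_{a/r}g(r)1_J(r\alpha-a)$. Then, uniformly in $g$ and $J$,
\[
\operatorname{Var}T\le L^{o(1)}\,\eta\sum_rg(r)^2 .
\]
\end{lemma}

\begin{proof}
Pairs of equal fractions contribute at most $2\eta\sum g(r)^2$ to $\EE T^2$. Hence
$\operatorname{Var}T\le2\eta\sum g(r)^2+\sum_{r,s}g(r)g(s)\mathcal K(r,s)$, where
\[
\mathcal K(r,s)=\EE\sum_{a,b:\ a/r\ne b/s}1_J(r\alpha-a)1_J(s\alpha-b)
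-|J|^2\frac{\varphi(r)\varphi(s)}{rs}
\]
and the sum is over $(a,r)=(b,s)=1$. Let $V(t)$ be the length of $(J/r)\cap(J/s-t)$. This function is unimodal,
has integral $|J|^2/(rs)$, is at most $2\eta/\max(r,s)$, and vanishes for $|t|>2\eta/\min(r,s)$.

Remove the coprimality conditions by M\"obius inversion. For $e\mid r$ and $e'\mid s$, put $d=r/e$ and $d'=s/e'$.
As $a$ runs over $0,\dots,d-1$ and $b$ over $\ZZ$, the difference $a/d-b/d'$ takes each value in
$[d,d']^{-1}\ZZ$ exactly $(d,d')$ times. Thus, with $\mu$ the M\"obius function,
\[
\mathcal K(r,s)=\sum_{e\mid r,\ e'\mid s}\mu(e)\mu(e')
\bigg((d,d')\sum_{n\ne0}V\Big(\frac n{[d,d']}\Big)-\frac{|J|^2}{ee'}\bigg).
\]
We bound the bracket in two ways. Comparing the sum with the integral of $V$ shows that it is
$O(\eta\,(r,s)/s)$. The bounds on the height and the support of $V$ show that each of its two terms is
$O(\eta^2/(ee'))$; here the omission of $n=0$ is essential. Taking a weighted geometric mean and using
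\eqref{eq.divisor}, we get for regular $r,s$
\[
|\mathcal K(r,s)|\le L^{o(1)}\eta^{1+\theta}\Big(\frac{(r,s)}s\Big)^{1-\theta}.
\]
Furthermore
\[
\sum_{s\le Q}\Big(\frac{(r,s)}s\Big)^{1-\theta}\le\sum_{d\mid r}\sum_{n\le Q/d}n^{\theta-1}
\ll Q^\theta\sum_{d\mid r}d^{-\theta}.
\]
So on regular integers the symmetric kernel $|\mathcal K|$ has row sums at most $\eta H^\theta L^{o(1)}$.
Now use $2|g(r)g(s)|\le g(r)^2+g(s)^2$. Since $H\le L^2$ and $\theta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop.stein}}

Write $\WW_i=(A_i,J_i,\tau_i)$. After translating $\alpha$ we may assume that $\tau_0=0$ and
$|\tau_i|\le2\eta/Q$. For \emph{every} $r\in\II$, whether or not it lies in $A_0$, define
\[
\Psi(r)=\frac1\eta\,\EE\sum_{a:\,(a,r)=1}1_{J_0}(r\alpha-a)\big(F_{a/r}(\alpha)-\EE F\big).
\]
The quantity to be estimated is $\eta\sum_{r\in A_0}\Psi(r)$. By \eqref{eq.major} and the Cauchy--Schwarz inequality,
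\begin{equation}\label{eq.start}
\Big|\eta\sum_{r\in A_0}\Psi(r)\Big|\le
\Lambda L^\eps\Big(\frac1Q\sum_{r\in\II}\nu_z(r)\Psi(r)^2\Big)^{1/2}.
\end{equation}

\paragraph{Step 1: an expression in linear forms.}
We use the coordinates \eqref{eq.coord}. A fraction $b/s\in\WW_i(\alpha)$ satisfies $|s\alpha-b|\le3\eta$.
Hence, for $\alpha=(a+y)/r$ with $y\in J_0$,
\begin{equation}\label{eq.count}
\#(\WW_i(\alpha)\setminus\{a/r\})=\sum_{(h,j)\in\mathcal H}\chi_{i,h}(hx+jr;\,r,y),
\end{equation}
where
\[
\chi_{i,h}(s;\,r,y)=1_{A_i}(s)\,1_{J_i}\Big(\frac{h+sy}r+\tau_is\Big).
\]
The right side of \eqref{eq.count} makes sense for all integers $x$. Substitute it into $P$, subtract
$\EE F$, and call the result $\Phi(r,x,y)$. Then $\Phi$ is a linear combination of $L^{O(1)}$
products of at most $k$ factors $\chi_{i,h}$, with coefficients of size $L^{O(1)}$. Unfolding the integral over
$\alpha$ gives
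\[
\Psi(r)=\frac1{\eta r}\sum_{\substack{1\le x\le r\\(x,r)=1}}\int_{J_0}\Phi(r,x,y)\,dy .
\]
In particular $|\Psi(r)|\le L^{O(1)}$.

\paragraph{Step 2: replacing $\nu_z$ by $\nu_w$.}
We claim that
\begin{equation}\label{eq.transfer}
\sum_{r\in\II}\Delta(r)\Psi(r)^2\ll QL^{-\infty}.
\end{equation}
Let $Y=\exp(\ell^{3/2})$, and split $\II$ into $O(Y)$ blocks of length at most $Q/Y$. On a block with
first element $r_0$, define $\Phi_0$ by replacing each $\chi_{i,h}(hx+jr;\,r,y)$ in $\Phi$ by
$\chi_{i,h}(hx+jr;\,r_0,y)$. Put
\[
\widetilde\Psi(r)=\frac1{\eta r_0}\sum_{\substack{d\mid r\\ d\le Y}}\mu(d)
\sum_{\substack{1\le x\le r\\ d\mid x}}\int_{J_0}\Phi_0(r,x,y)\,dy .
\]
For $s\in A_i$, the set of $y$ with $\chi_{i,h}(s;\,r,y)=1$ is the interval
$(r(J_i-\tau_is)-h)/s$. Replacing $r$ by $r_0$, with $s$ fixed, moves its endpoints by at most $3\eta L^\eps/Y$.
Also $r/r_0=1+O(L^\eps/Y)$. Consequently $|\widetilde\Psi(r)|\le L^{O(1)}$ and
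\[
\sum_{r\in\II}|\Psi(r)-\widetilde\Psi(r)|\le
L^{O(1)}\sum_{r\le Q}\Big(\frac1Y+\sum_{d\mid r,\ d>Y}\frac1d\Big)\le\frac{QL^{O(1)}}Y .
\]
For $X\in\{w,z\}$ we have
\begin{equation}\label{eq.nu2}
\sum_{1\le r\le Q}\nu_X(r)^2\le\sum_{1\le r\le Q}4^{\omega(r)}\ll QL^3 .
\end{equation}
By the Cauchy--Schwarz inequality, it is therefore enough to prove \eqref{eq.transfer} for $\widetilde\Psi$.

Expand $\widetilde\Psi(r)^2$, with variables $d,x,y$ in one factor and $d',x',y'$ in the other.
Fix the block, the values of $d,d',y,y'$, and one product from each copy of $\Phi_0$.
Then $r$ runs over an arithmetic progression, namely the multiples of $[d,d']$ in the block.
Every remaining factor other than $\Delta(r)$ is an indicator function of one of the forms
\[
x,\quad x-r,\quad hx+jr,\quad x',\quad x'-r,\quad h'x'+j'r\qquad(h,h'\ne0).
\]
There are at most $2k+4$ such factors, so Lemma \ref{lem.uniform} applies. Summing and integrating over the
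fixed data gives
\[
\Big|\sum_{r\in\II}\Delta(r)\widetilde\Psi(r)^2\Big|\le QL^{O(1)}Y^3w^{-2^{-2k-6}}\ll QL^{-\infty},
\]
because $\log w=\ell^2$. This proves \eqref{eq.transfer}.

By \eqref{eq.irregular} and \eqref{eq.nu2}, the irregular $r$ contribute $O(QL^{-\infty})$ to
$\sum\nu_w(r)\Psi(r)^2$. Let $g(r)=\Psi(r)$ for regular $r\in\II$, and $g(r)=0$ otherwise. We have shown that
\begin{equation}\label{eq.dense}
\sum_{r\in\II}\nu_z(r)\Psi(r)^2\le L^{o(1)}\sum_rg(r)^2+O(QL^{-\infty}).
\end{equation}

\paragraph{Step 3: the unweighted mean square.}
Let $T$ be the function in Lemma \ref{lem.variance} for this $g$ and $J=J_0$. By the definition of $\Psi$,
\begin{align*}
\eta\sum_rg(r)^2&=\eta\sum_rg(r)\Psi(r)\\
&=\operatorname{Cov}(T,F)+\EE\sum_{a/r}g(r)1_{J_0}(r\alpha-a)(F_{a/r}-F).
\end{align*}
Lemma \ref{lem.variance} bounds the covariance by $L^{o(1)}(\eta\sum g^2)^{1/2}\|F\|_2$.
The Cauchy--Schwarz inequality, applied to the sum and the integral together, bounds the last term by
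$(2\eta\sum g^2)^{1/2}(\EE\Gamma)^{1/2}$. Since $\eta Q=H$, it follows that
\[
\frac1Q\sum_rg(r)^2\le\frac{L^{o(1)}}H\,\EE(F^2+\Gamma).
\]
Combining this with \eqref{eq.dense} and \eqref{eq.start} proves the proposition.
\hfill$\square$

\end{document}
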